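# Quadratic Birkhoff normal forms and optimality of the Bruno condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that the Bruno condition is necessary in the theorem of Bruno and Rüssmann at a real elliptic singular point with two degrees of freedom. For every non-Bruno ratio of frequencies there is a real analytic hamiltonian with quadratic Birkhoff normal form and no convergent normalization. Likewise, every non-Bruno number is the rotation number of a real analytic area preserving diffeomorphism of the sphere which is smoothly conjugate to a rotation but not analytically linearizable at either fixed point.*

## Introduction

Consider a real analytic hamiltonian flow
$$\dot q_k=H_{p_k},\qquad \dot p_k=-H_{q_k},\qquad k=1,\dots,n,$$
near an elliptic singular point,
$$H=H_2+O(3),\qquad H_2=\sum_{k=1}^n\frac{\omega_k}{2}(q_k^2+p_k^2),$$
with rationally independent frequencies $\omega_k$. A formal symplectic change of variables, called a normalization, turns $H$ into a series in the $q_k^2+p_k^2$, the Birkhoff normal form. We first recall what is known about the convergence of these two objects.

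C. L. Siegel [Si] proved that normalizations generically diverge. R. Pérez-Marco [PM1] proved that, for fixed $H_2$, the normal form either always converges or generically diverges, and he suggested that the answer might depend on the arithmetic of the frequencies. After examples of X. Gong [Go] with Liouville frequencies, R. Krikorian [Kr] and B. Fayad [Fa] showed that generic divergence holds whatever the frequencies are.

Arithmetic does enter in the classical convergence theorem. An irrational number is a *Bruno number* if the denominators $Q_j$ of its convergents satisfy
$$\sum_j\frac{\log Q_{j+1}}{Q_j}<+\infty .$$
For $n=2$, the theorem of H. Rüssmann [Ru1] and A. D. Bruno [Br] states that if the normal form is $H_2$ and $\omega_1/\omega_2$ is a Bruno number, then some normalization converges. Rüssmann [Ru2] also proved that a real analytic area preserving germ which is formally conjugate to a rotation with Bruno rotation number is analytically conjugate to it.

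Is the Bruno condition the right one? For holomorphic germs in one variable it is, by J.-C. Yoccoz's theorem [Yo], and so it is for saddles of holomorphic vector fields in the plane [PM-Y]. Cotangent lifts of these examples settle the question for complex hamiltonians. Yoccoz's results have also been transferred to invariant curves of twist maps [Bo] and to hyperbolic Bishop surfaces [Ch].

The real elliptic case is different. Every monomial comes with its complex conjugate, and their Poisson bracket, divided by the small divisor, feeds the normal form. So the terms which make the normalization diverge also tend to destroy the hypothesis. The hamiltonians with quadratic normal form are defined by infinitely many non-linear equations, and the dichotomy of [PM1] does not apply to them. In [Kr, section 1.1] it is listed as an open question whether a trivial normal form implies integrability with no arithmetic assumption at all. For maps, P. Berger [Be] has since constructed transitive analytic pseudo-rotations, which show that some assumption is needed. Their rotation numbers are Liouville numbers produced by the construction. This is the closest earlier result that we know.

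We obtain the exact condition.

**Theorem 1.** *Let $n=2$, and let $\omega_1,\omega_2$ be real numbers of arbitrary signs with irrational ratio. Every real analytic hamiltonian with Birkhoff normal form $H_2$ has a convergent normalization if and only if $\omega_1/\omega_2$ is a Bruno number.*

*More precisely, if $\omega_1/\omega_2$ is not a Bruno number, there is a real analytic $H=H_2+O(3)$ which is conjugate to $H_2$ by a germ of $C^\infty$ symplectic diffeomorphism, and which has no analytic first integral at $0$ functionally independent of $H$.*

**Theorem 2.** *Let $\alpha$ be irrational. Every real analytic area preserving germ of $(\mathbf R^2,0)$ formally conjugate to the rotation of angle $2\pi\alpha$ is analytically conjugate to it if and only if $\alpha$ is a Bruno number.*

*More precisely, if $\alpha$ is not a Bruno number, there is a real analytic area preserving diffeomorphism of the sphere $\mathbf S^2$ which is $C^\infty$ conjugate to the rotation of angle $2\pi\alpha$, and which is not analytically linearizable at either of its two fixed points.*

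In the language of [PM1], the hamiltonians of theorem 1 have the simplest possible normal form and the least possible degree of integrability, $\iota(H)=1$. Adding uncoupled oscillators gives a divergent normalization with quadratic normal form for any $n$, as soon as one ratio $\omega_j/\omega_k$ is not a Bruno number.

The maps of theorem 2 have only two periodic points. For holomorphic germs in one variable, the absence of periodic orbits near the fixed point allows linearization under a weaker arithmetic condition [PM2]. The absence of real periodic orbits gives no such gain here.

We do not determine the exact condition for $n\geq3$. Our examples are stable in the real domain, so they do not decide Lyapunov stability for a given non-Bruno frequency.

The proof has two parts. In section 1 we construct a holomorphic hamiltonian system, with no reality condition, which is linearizable where an action variable $I$ has non-negative imaginary part and is unstable on the other side. In section 2 we keep the unstable half and glue it to its mirror image along $\{\operatorname{Im}I=0\}$. The resulting system is real, and its normal form is automatically quadratic.

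The construction along the continued fraction follows the scheme of [Yo] and [PM2], and the use of the two holonomies of a saddle comes from [PM-Y]. Gluing data which decay at both ends of a line appear in J. Écalle's synthesis [Ec] and in the work of Gaiotto, Moore and Neitzke [GMN], where Liouville's theorem also controls a symplectic form. Gluing by means of the Newlander–Nirenberg theorem goes back to Malgrange and to Martinet and Ramis [MR], and Berger [Be] also obtains his maps by changing the analytic structure.

## 1) A complex system linearizable over a half plane.

### a) Notation and a difference equation.

We use coordinates $(\theta,I)$ and the maximum norm in $\mathbf C^2$. We put
$$e(\theta)=e^{2\pi i\theta},\qquad T_a(\theta,I)=(\theta+a,I),\qquad \mu(\theta)=\min(1,e^{-\pi\operatorname{Im}\theta}).$$
A map is symplectic if it preserves $d\theta\wedge dI$. The letter $C$ denotes universal constants.

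Let $\Pi_\eta=\{\operatorname{Im}\theta>0,\ \operatorname{Im}I>-\eta\}$. We denote by $\mathcal S(a,\eta)$ the set of holomorphic symplectic maps $F:\Pi_\eta\to\mathbf C^2$ which commute with $T_1$ and satisfy
$$|F-T_a|\leq|e(\theta)| .$$

**Lemma 1.1.** *There is a linear operator $\mathcal L$ with the following property. If $v$ is holomorphic for $|\operatorname{Re}\theta|<1/8$ and $|v(\theta)|\leq e^{-2\pi|\operatorname{Im}\theta|}$, then $u=\mathcal Lv$ is holomorphic for $-1/8<\operatorname{Re}\theta<9/8$, and*
$$u(\theta+1)-u(\theta)=v(\theta),\qquad |u(\theta)|\leq C\mu(\theta).$$

**Proof.** Let $k(t)=e(t)/(1-e(t))$. For real $l$ with $|l|\leq1/16$, and $l<\operatorname{Re}\theta<l+1$, put
$$u(\theta)=\int_{l-i\infty}^{l+i\infty}v(\xi)\,k(\theta-\xi)\,d\xi .$$
These definitions agree on overlaps by Cauchy's theorem. The residue formula gives the difference equation for $|\operatorname{Re}\theta|<1/16$, and the equation then extends $u$ to the whole strip.

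If $-1/32\leq\operatorname{Re}\theta\leq33/32$, we can choose $l$ so that $\operatorname{Re}\theta-l$ is at distance at least $1/32$ from the integers. Then $|k(\theta-\xi)|\leq C\mu(\theta-\xi)$, which gives the bound. On the rest of the strip the bound follows from the equation. $\diamondsuit$

### b) Realization of a holonomy.

Fix
$$0<\varepsilon<1,\qquad 0<\delta\leq1/100,\qquad 9/10\leq\eta\leq1,\qquad h=C_*\log(1/\delta),$$
where $C_*$ is a large universal constant. Define
$$A_s(\theta,I)=\Big(s+\frac{\theta+I+ih}{\varepsilon},\,I\Big),\qquad \varphi(\theta,I)=(\theta,\,I+ie(\theta)),$$
$$D=\{-1/10<\operatorname{Re}\theta<11/10,\ \operatorname{Im}I>-\eta+\delta/2\}.$$
We are going to glue the two sides of $D$ by a given map $G$. The shear $\varphi$ pushes the lower end of the line $\operatorname{Re}\theta=0$ into the region where $G$ is close to a translation, so the gluing can be done along the whole line.

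**Proposition 1.2.** *Let $G\in\mathcal S(1/\varepsilon,\eta)$. For $\operatorname{Im}s>-1/2$ there are injective symplectic maps $\Phi_s:D\to\mathbf C^2$, holomorphic in all variables and $1$-periodic in $s$, with $|\Phi_s-\mathrm{id}|\leq\delta\mu(\theta)$, such that $R_s=A_s\circ\varphi\circ\Phi_s$ satisfies*
$$R_s\circ T_1=G\circ R_s\qquad\text{for }|\operatorname{Re}\theta|<1/10.\tag{1}$$
*The curves $s\mapsto(\theta,I)\in D$ along which $R_s$ is constant are the solutions of a system*
$$\frac{d\theta}{ds}=-\varepsilon+e(\theta)\,c_I(I,e(s)),\qquad \frac{dI}{ds}=-2\pi i\,e(\theta)\,c(I,e(s)).\tag{2}$$
*Here $c(I,\tau)$ is holomorphic for $\operatorname{Im}I>-\eta+\delta/2$, $|\tau|<e^\pi$, and $|c|+|c_I|\leq C\varepsilon$.*

**Proof.** Let
$$B_s=(A_s\varphi)^{-1}\circ G\circ(A_s\varphi)=T_1+\gamma_s .$$
This map is symplectic, and it is $1$-periodic in $s$ because $G$ commutes with $T_1$. We estimate it for $|\operatorname{Re}\theta|<1/6$, $\operatorname{Im}I>-\eta$ and $\operatorname{Im}s>-1$.

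Write $y=\operatorname{Im}\theta$ and $(\zeta,J)=A_s\varphi(\theta,I)$. Let $m(y)=y$ for $y\geq0$ and $m(y)=2|y|$ for $y<0$. Since $y+\frac12e^{-2\pi y}\geq m(y)$, we have
$$\operatorname{Im}J\geq\operatorname{Im}I+\tfrac12e^{-2\pi y},\qquad \operatorname{Im}\zeta\geq m(y)+h-2 .$$
So $(\zeta,J)\in\Pi_\eta$, and $(g_1,g_2)=(G-T_{1/\varepsilon})(\zeta,J)$ is bounded by $Ce^{-2\pi h}e^{-2\pi m(y)}$. The two components of $\gamma_s$ are
$$\varepsilon g_1-g_2,\qquad g_2-ie(\theta)\big(e(\varepsilon g_1-g_2)-1\big).$$
Therefore
$$|\gamma_s(\theta,I)|\leq Ce^{-2\pi h}e^{-2\pi|y|}.\tag{3}$$

Now fix $s$, and fix $I$ with $\operatorname{Im}I>-\eta+\delta/4$. We solve
$$u=\mathcal L\big[\theta\mapsto\gamma_s\big((\theta,I)+u(\theta)\big)\big]$$
among holomorphic $\mathbf C^2$-valued functions on $-1/8<\operatorname{Re}\theta<9/8$ bounded by $\delta/8$. By (3), Cauchy's estimates and lemma 1.1, the right hand side is bounded by $Ce^{-2\pi h}\mu(\theta)$ and has Lipschitz constant at most $Ce^{-2\pi h}/\delta$. So it is a contraction when $C_*$ is large. Its fixed point is holomorphic in $(I,s)$ and $1$-periodic in $s$.

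Put $\Phi_s=\mathrm{id}+u$. Then $\Phi_s\circ T_1=B_s\circ\Phi_s$, which is (1). For $C_*$ large, $u$ and its first derivatives in $\theta,I,s$ are bounded by $\delta\mu(\theta)$ on $D$ when $\operatorname{Im}s>-1/2$. Since $D$ is convex, $\Phi_s$ is injective.

The jacobian of $\Phi_s$ is $1$-periodic in $\theta$ because $B_s$ is symplectic. It thus extends to a bounded entire function of $\theta$, which tends to $1$ as $\operatorname{Im}\theta\to+\infty$. By Liouville's theorem $\Phi_s$ is symplectic.

Finally, $R_s$ is constant along the solutions of the time dependent vector field
$$Z=(D\Phi_s)^{-1}(V\circ\Phi_s-\partial_s\Phi_s),\qquad V=(-\varepsilon,-2\pi\varepsilon e(\theta)).$$
This field is $1$-periodic in $s$. It is $1$-periodic in $\theta$ by (1), since $G$ does not depend on $s$. It satisfies $|Z|\leq C(1+\varepsilon|e(\theta)|)$ and tends to $(-\varepsilon,0)$ as $\operatorname{Im}\theta\to+\infty$. Liouville's theorem in the variable $e(\theta)$ gives
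$$Z=(-\varepsilon,0)+e(\theta)Z_1(I,s),\qquad |Z_1|\leq C\varepsilon .$$
Being bounded and periodic, $Z_1$ is a holomorphic function of $\tau=e(s)$, including at $\tau=0$. The jacobian of $R_s$ is constant, so $Z$ has zero divergence. This gives the form (2). $\diamondsuit$

The inverse of $\Phi_s$ is defined for $-1/20<\operatorname{Re}\theta<21/20$, $\operatorname{Im}I>-3/4$, and there it is within $2\delta\mu(\theta)$ of the identity. Hence
$$|(\varphi\Phi_s)^{-1}-\mathrm{id}|\leq e^{-\pi\operatorname{Im}\theta}\quad\text{for }-\tfrac1{20}<\operatorname{Re}\theta<\tfrac{21}{20},\ \ \operatorname{Im}\theta\geq1,\ \ \operatorname{Im}I\geq-\tfrac12 .\tag{4}$$

We denote by $\hat F$ the flow of (2) from $s=0$ to $s=-1$.

**Corollary 1.3.** *Let $0\leq t\leq\frac1{4\pi}\log\frac1\varepsilon$ and $P(\theta,I)=(\theta+tI+ih,I)$. Then $F=P^{-1}\circ\hat F\circ P$ belongs to $\mathcal S(\varepsilon,\eta-\delta)$.*

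**Proof.** Let $(\theta,I)\in\Pi_{\eta-\delta}$. Near the segment $s\mapsto T_{-\varepsilon s}P(\theta,I)$, $-1\leq s\leq0$, the non-constant part of (2) is bounded by
$$C\varepsilon e^{2\pi t}e^{-2\pi h}|e(\theta)|\leq C\sqrt\varepsilon\,e^{-2\pi h}|e(\theta)| .$$
This is less than $\delta/4$, so the solution exists up to $s=-1$. We get
$$|F-T_\varepsilon|\leq C(1+t)\sqrt\varepsilon\,e^{-2\pi h}|e(\theta)|\leq|e(\theta)| ,$$
because $(1+t)\sqrt\varepsilon$ is bounded. $\diamondsuit$

### c) Iteration along the continued fraction.

From now on $\alpha\in(0,1)$ is an irrational non-Bruno number. Put
$$\alpha_0=\alpha,\qquad \alpha_{n+1}=1/\alpha_n-\lfloor1/\alpha_n\rfloor,\qquad \beta_0=1,\qquad \beta_{n+1}=\beta_n\alpha_n .$$
We use two classical facts (see [Yo]): $\beta_{n+2}\leq\beta_n/2$, and $\alpha$ is a Bruno number exactly when $\sum\beta_n\log(1/\alpha_n)$ converges. Choose
$$\delta_n=\frac{2^{-n}}{100},\quad \eta_n=1-2\delta_n,\quad h_n=C_*\log\frac1{\delta_n},\quad t_n=\min\Big(\frac1{4\pi}\log\frac1{\alpha_n},\ \frac1{\beta_n}\Big).$$
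Then $\eta_n=\eta_{n+1}-\delta_n$, and
$$\sum_n\beta_nh_n<+\infty,\qquad \sum_n\beta_nt_n=+\infty .\tag{5}$$

Given $F_{n+1}\in\mathcal S(\alpha_{n+1},\eta_{n+1})$, we apply proposition 1.2 and corollary 1.3 with
$$\varepsilon=\alpha_n,\quad \delta=\delta_n,\quad \eta=\eta_{n+1},\quad t=t_n,\quad G=G_n=T_{\lfloor1/\alpha_n\rfloor}\circ F_{n+1}.$$
We obtain the objects of level $n$: $A_{n,s}$, $\Phi_{n,s}$, $R_{n,s}$, $c_n$, $\hat F_n$, $P_n$, and $F_n\in\mathcal S(\alpha_n,\eta_n)$.

Starting from $F_N=T_{\alpha_N}$, this defines the levels $N-1,\dots,0$, which we call the finite tower of length $N$. All bounds are independent of $N$. By Montel's theorem and a diagonal extraction, every level converges locally uniformly along a sequence $N\to+\infty$. The limit is an infinite tower for which the conclusions of proposition 1.2 and corollary 1.3 hold at every level.

Let $c=c_0$ be the function at level $0$ of the infinite tower. In the variables $x=e(\theta)$, $\tau=e(s)$, the system of level $0$ reads
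$$\frac{dx}{ds}=2\pi i\,x(-\alpha+xc_I),\qquad \frac{dI}{ds}=-2\pi i\,xc,\qquad \frac{d\tau}{ds}=2\pi i\,\tau .\tag{6}$$
Its holonomy $\hat F_0$ is holomorphic in $(x,I)$ near the line $x=0$, $\operatorname{Im}I>-1/2$, and fixes every point of this line.

### d) Linearization for $\operatorname{Im}I\geq0$.

**Proposition 1.4.** *There are $\rho>0$ and functions $a,b$ of $(x,I,\tau)$, of class $C^\infty$ on $\{|x|<\rho,\ \operatorname{Im}I\geq0,\ |\tau|<2\}$ and holomorphic in the interior, with the following properties. The maps*
$$\mathcal W_\tau(x,I)=(xe^{xa},\,I+xb)$$
*preserve $dx\wedge dI/x$, and $(x,I,\tau)\mapsto(\mathcal W_\tau(x,I),\tau)$ sends the solutions of the linear system, obtained by putting $c=0$ in (6), to solutions of (6).*

**Proof.** We work first in the finite tower of length $N$. Let $Y$ be a large constant and
$$\Sigma_n=\{\operatorname{Im}\theta\geq Y/\beta_n,\ \operatorname{Im}I\geq0\}.$$
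Then $P_n(\Sigma_n)\subset\Sigma_n$, and $A_{n,s}(\Sigma_n)\subset\Sigma_{n+1}$ for $\operatorname{Im}s>-1/2$. This is where the sign of $\operatorname{Im}I$ is used.

We construct, by descending induction, symplectic maps $W_n$ on $\Sigma_n$ which commute with $T_1$, satisfy $F_n\circ W_n=W_n\circ T_{\alpha_n}$, and are such that $W_n-\mathrm{id}\to0$ as $\operatorname{Im}\theta\to+\infty$. Start with $W_N=\mathrm{id}$.

Suppose that $W_{n+1}$ is given and is within $10^{-4}$ of the identity; this bound is checked below. On the part of $\Sigma_n$ where $-1/50<\operatorname{Re}\theta<51/50$, estimate (4) allows us to define
$$\hat W_{n,s}=(\varphi\Phi_{n,s})^{-1}\circ\big(A_{n,s}^{-1}\circ W_{n+1}\circ A_{n,s}\big).\tag{7}$$
Thus $R_{n,s}\hat W_{n,s}=W_{n+1}A_{n,s}$. For $|\operatorname{Re}\theta|<1/50$, equation (1) gives
$$R_{n,s}\hat W_{n,s}T_1=W_{n+1}T_{1/\alpha_n}A_{n,s}=G_nW_{n+1}A_{n,s}=R_{n,s}T_1\hat W_{n,s}.$$
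Since $R_{n,s}$ is injective, $\hat W_{n,s}$ commutes with $T_1$ and so extends to $\Sigma_n$. It is symplectic and $1$-periodic in $s$, and $\hat W_{n,s}-\mathrm{id}\to0$ as $\operatorname{Im}\theta\to+\infty$.

The point $A_{n,s}(\theta-\alpha_ns,I)$ does not depend on $s$. Therefore $s\mapsto\hat W_{n,s}(\theta-\alpha_ns,I)$ solves (2). In particular $\hat F_n\hat W_{n,0}=\hat W_{n,0}T_{\alpha_n}$, and we put
$$W_n=P_n^{-1}\circ\hat W_{n,0}\circ P_n .$$

Fix $k\geq0$ and let $d_n$ be the $C^k$ norm of $W_n-\mathrm{id}$ on $\Sigma_n$. Conjugation by $A_{n,s}$ multiplies such a norm by at most $2(2/\alpha_n)^k$. Conjugation by $P_n$ multiplies it by at most $(1+t_n)^{k+1}\leq(2/\beta_n)^{k+1}$. By (4) and Cauchy's estimates, the first factor in (7) differs from the identity by $O(e^{-\pi Y/\beta_n})$ in $C^k$ norm on the relevant set.

So if $M_n=(L_k/\beta_n)^{2k+2}$, with $L_k\geq100$ large enough and depending only on $k$, the chain rule gives
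$$d_n\leq M_{n+1}d_{n+1}+M_ne^{-\pi Y/\beta_n}\qquad\text{whenever }M_{n+1}d_{n+1}\leq1 .$$
By descending induction,
$$M_0\cdots M_n\,d_n\leq\sum_{m\geq n}(M_0\cdots M_m)M_m\,e^{-\pi Y/\beta_m}\tag{8}$$
as long as the right hand side is at most $1$. The series converges, because $1/\beta_m$ grows at least geometrically and $\log(M_0\cdots M_m)=O\big((1+\log(1/\beta_m))^2\big)$.

Choose $Y$ so that for $k=0$ the whole series is at most $1$. Then $d_n\leq10^{-4}$ at every level, which justifies the construction. For any other $k$, (8) applies from some level $n_k$ on, and $n_k$ does not depend on $N$. Applying the chain rule at the finitely many remaining levels, we see that the $C^k$ norm of $\hat W_{0,s}-\mathrm{id}$ is bounded independently of $N$ and $s$.

Now $\hat W_{0,s}-\mathrm{id}$ is bounded and periodic in $\theta$ and $s$. So it is holomorphic in $(x,\tau)$, including at $x=0$ and $\tau=0$, and it vanishes at $x=0$. Cauchy's estimates in $(x,\tau)$ give uniform bounds for all its derivatives in $(x,I,\tau)$, and for those of its quotient by $x$, when $|x|<\rho=\frac12e^{-2\pi Y}$ and $|\tau|<2$. Ascoli's theorem lets us pass to the limit $N\to+\infty$ along a further subsequence. $\diamondsuit$

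### e) Instability for $\operatorname{Im}I<0$.

We call a fixed point *stable* if the orbits starting close enough to it stay in any given neighborhood for all positive and negative times. For flows, time is real.

**Proposition 1.5.** *For every real $I_0$, the fixed point $(x,I)=(0,I_0)$ of $\hat F_0$ is not stable.*

**Proof.** Fix $0<\kappa<1/20$, and let $Y\geq2$ be so large that $\sum_me^{-\pi(Y+h_m)}<\kappa/2$. It is enough to find a finite orbit segment of $\hat F_0$ in $\{\operatorname{Im}\theta\geq Y\}$ with $|I-I_0|\leq3\kappa$ at one end and $|I-I_0|\geq1/8$ at the other. We take $\theta$ modulo $1$.

*Choice of a level.* By (5), the sums
$$U_n=\sum_{j=1}^n\Big(\beta_j(\kappa t_j-2h_j-1)-\beta_{j-1}(Y+2h_{j-1})\Big)$$
tend to $+\infty$. So we can choose $n\geq1$ with $\delta_n<\kappa/4$ and $U_n\geq U_m$ for all $0\leq m<n$. In particular $\kappa t_n>1$, hence $\alpha_n<1/4$.

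Define $y_n=0$ and, for $m<n$,
$$y_m=\alpha_m(y_{m+1}-1+\kappa t_{m+1}-h_{m+1})-h_m .$$
Multiplying by $\beta_m$ and summing, we get
$$\beta_m(y_m+h_m)\geq\sum_{j=m+1}^n\beta_j(\kappa t_j-2h_j-1)\geq\beta_m(Y+2h_m).$$
Thus
$$y_m\geq Y+h_m\qquad\text{for }m<n.\tag{9}$$
We construct orbit segments $S_m$ of $\hat F_m$, for $m=n,\dots,0$, with
$$S_m\subset\{\operatorname{Im}\theta\geq y_m-1,\ \ -1/2<\operatorname{Im}I\leq-\kappa\}.\tag{10}$$

*The segment at level $n$.* Put
$$\theta(s)=\tfrac12+\tfrac{i\log8}{2\pi}-\alpha_ns,\qquad I(s)=I_0-i(2\kappa+\tfrac18)-ie(\theta(s)).$$
While $0\leq\operatorname{Re}\theta(s)\leq1/2$, the curve $\Phi_{n,s}^{-1}(\theta(s),I(s))$ solves (2), since $R_{n,s}$ is constant along it. It stays within $\kappa/2$ of $(\theta(s),I(s))$.

The point $I(s)$ moves on a circle of radius $1/8$, starting from its highest point $I_0-2i\kappa$. As $\alpha_n<1/4$, there is an integer $s_1>0$ with $0\leq\operatorname{Re}\theta(s_1)\leq1/4$, and then $\operatorname{Im}I(s_1)\leq-2\kappa-1/8$. Let $S_n$ consist of the points of the solution at the times $0,1,\dots,s_1$.

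*Passage from level $m+1$ to level $m$.* By (10), the points of $P_{m+1}^{-1}(S_{m+1})$ satisfy
$$\operatorname{Im}\theta\geq y_{m+1}-1+\kappa t_{m+1}-h_{m+1}=(y_m+h_m)/\alpha_m>0 .$$
So they lie in $\Pi_{\eta_{m+1}}$, and they lift to an orbit segment of $G_m$.

Let $z$ be a point of this lift. For real $s$, the point $A_{m,s}^{-1}(z)$ has the same $I$ coordinate as $z$, has $\operatorname{Im}\theta\geq y_m$, and moves horizontally with speed $-\alpha_m$. While its $\operatorname{Re}\theta$ lies in $(-1/20,21/20)$, define
$$\ell_z(s)=(\varphi\Phi_{m,s})^{-1}A_{m,s}^{-1}(z).$$
This is a solution of (2) at level $m$, on a time interval of length greater than $1$. By (4) it stays within $e^{-\pi y_m}$ of $A_{m,s}^{-1}(z)$.

Consider the time $s$ at which $A_{m,s}^{-1}(z)$ has $\operatorname{Re}\theta=0$. Equation (1) gives $R_{m,s}(T_1\ell_z(s))=G_m(z)$. So $A_{m,s}^{-1}G_m(z)$ has $\operatorname{Re}\theta$ within $1/50$ of $1$ and, if $G_m(z)$ belongs to the segment,
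$$\ell_{G_m(z)}(s)=T_1\ell_z(s).$$
Thus the arcs $\ell_z$ join, modulo $T_1$, into a single solution. Every arc contains an integer time. Let $S_m$ consist of the points of this solution at the integer times, from one in the first arc to one in the last.

Every point of $S_m$ has its $I$ coordinate within $e^{-\pi y_m}$ of that of a point of $S_{m+1}$, and ends correspond to ends. By (9), all these errors, together with the error at level $n$, add up to less than $\kappa$. So (10) holds at each step, and $S_0$ is the required segment. $\diamondsuit$

## 2) Proof of the theorems.

### a) Two lemmas.

The first lemma produces the real structure.

**Lemma 2.1 (Reflection).** *Let $(M,J_0,\Omega_0)$ be a connected holomorphic symplectic manifold. Let $\sigma$ be an antiholomorphic involution with $\sigma^*\Omega_0=\overline{\Omega_0}$, and let $I$ be a non-constant holomorphic function with $I\circ\sigma=\bar I$. Put $M^\pm=\{\pm\operatorname{Im}I\geq0\}$.*

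*Let $\psi$ be a $C^\infty$ diffeomorphism from $M$ onto an open subset of a holomorphic symplectic manifold $(M',J',\Omega')$, which is holomorphic and symplectic on $\{\operatorname{Im}I>0\}$. Then $M$ carries a complex structure $J$ and a $J$-holomorphic symplectic form $\Omega$ such that:*

1. *$J=\psi^*J'$ and $\Omega=\psi^*\Omega'$ on $M^-$;*
2. *$J=J_0$ and $\Omega=\Omega_0$ at the points where $\operatorname{Im}I=0$;*
3. *$\sigma$ is $J$-antiholomorphic and $\sigma^*\Omega=\overline\Omega$.*

**Proof.** The map $I$ is open, so $M^+$ is the closure of $\{\operatorname{Im}I>0\}$. Hence $J^-=\psi^*J'$ and $\Omega^-=\psi^*\Omega'$ coincide with $J_0$ and $\Omega_0$ on $M^+$. Their mirror images $J^+=-\sigma^*J^-$ and $\Omega^+=\overline{\sigma^*\Omega^-}$ coincide with $J_0$ and $\Omega_0$ on $M^-$. Put
$$J=J^-+J^+-J_0,\qquad \Omega=\Omega^-+\Omega^+-\Omega_0 .$$
These tensors are smooth, and they equal $J^\pm,\Omega^\pm$ on $M^\pm$. So $J$ is an almost complex structure and $\Omega$ is a non-degenerate form of type $(2,0)$.

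The Nijenhuis tensor of $J$ and the form $d\Omega$ vanish on the dense set $\{\operatorname{Im}I\neq0\}$, hence everywhere. By the Newlander–Nirenberg theorem [NN], $J$ is a complex structure. A closed form of type $(2,0)$ is holomorphic. The three properties hold by construction. $\diamondsuit$

The fixed set $\operatorname{Fix}\sigma$ is contained in $\{\operatorname{Im}I=0\}$. It keeps its smooth structure and its symplectic form. It receives a new real analytic structure, whose complexification is $(M,J)$.

The second lemma passes from cartesian variables to the variables $(x,I)$.

**Lemma 2.2.** *Let $F$ be a germ of biholomorphism of $(\mathbf C^2,0)$, with coordinates $(x,u)$. Suppose that the germs $(x,v)\mapsto F^k(x,xv)$, $k\in\mathbf Z$, extend holomorphically to a fixed bidisk with a common bound. Then $0$ is stable for $F$.*

**Proof.** Write $F^k=\sum f^{(k)}_{jl}x^ju^l$, so that $F^k(x,xv)=\sum f^{(k)}_{jl}x^{j+l}v^l$. If the bidisk has radius $r$ and the bound is $B$, then $|f^{(k)}_{jl}|\leq Br^{-j-2l}$. So the germs $F^k$ extend to $|x|<r/2$, $|u|<r^2/2$, with bound $4B$.

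By the Schwarz lemma, these extensions satisfy $|F^k(z)|\leq B'|z|$ with $B'$ independent of $k$. On a small ball they therefore take values in the domains of $F$ and $F^{-1}$. By induction and the identity theorem, they are the true iterates there. $\diamondsuit$

### b) Proof of theorem 1.

The sufficiency of the Bruno condition is the theorem of Bruno and Rüssmann. Assume that $\omega_1/\omega_2$ is not a Bruno number. After exchanging the indices and multiplying $H$ by a constant, we may suppose that $(\omega_1,\omega_2)=(-\alpha,\pm1)$, with $\alpha\in(0,1)$ not a Bruno number.

*The complex hamiltonian.* On $\mathbf C^4$ consider
$$\Omega_0=i(dx_1\wedge dy_1+dx_2\wedge dy_2),\qquad \sigma(x_1,y_1,x_2,y_2)=(\bar y_1,\bar x_1,\pm\bar y_2,\pm\bar x_2),$$
$$I=x_1y_1,\qquad K_2=-\alpha x_1y_1+x_2y_2,\qquad K=K_2+x_1\,c(x_1y_1,x_2).$$
On $\operatorname{Fix}\sigma$ the form $\Omega_0$ is real and $K_2=-\alpha|x_1|^2\pm|x_2|^2$. In linear symplectic coordinates this is $H_2$. In the variables $(x,I,\tau)=(x_1,x_1y_1,x_2)$, the flow of $K$ gives the system (6), up to a constant real factor in the time.

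We lift the conjugacy of proposition 1.4. Put
$$k(x,I,\tau)=-\alpha I+xc(I,\tau),\qquad E(x,I,\tau)=k(\mathcal W_\tau(x,I),\tau)+\alpha I .$$
At $\tau=0$, the map $\mathcal W_0$ preserves $dx\wedge dI/x$ and conjugates the autonomous fields with hamiltonians $-\alpha I$ and $k(\cdot,\cdot,0)$. So $E(\cdot,\cdot,0)$ is constant, and it vanishes at $x=0$. Hence $E=-\tau g$, where $g$ has the same regularity as $a$ and $b$.

Extend $a,b,g$ to smooth functions on a full neighborhood of $0$, and define
$$\psi(x_1,y_1,x_2,y_2)=\big(x_1e^{x_1a},\ (y_1+b)e^{-x_1a},\ x_2,\ y_2+g\big),$$
where $a,b,g$ are evaluated at $(x_1,x_1y_1,x_2)$. On $\{\operatorname{Im}I\geq0\}$ this map lifts $\mathcal W$, and $K\circ\psi=K_2$.

It is also symplectic there. Indeed, for $x\tau\neq0$,
$$-i\,\Omega_0=\Big(\frac{dx}x\wedge dI-\frac{d\tau}\tau\wedge dk\Big)+\frac{d\tau}\tau\wedge dK .$$
The form in brackets is the only $2$-form in $(x,I,\tau)$ which restricts to $dx\wedge dI/x$ on the slices $\tau=\text{const}$ and has the field (6) in its kernel. So $\mathcal W$ pulls it back to the corresponding form for $c=0$. The last term pulls back to $\frac{d\tau}\tau\wedge dK_2$. By continuity, $\psi^*\Omega_0=\Omega_0$ on all of $\{\operatorname{Im}I\geq0\}$. In particular $\psi$ is a diffeomorphism on a small ball $M$ centered at $0$.

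*The real hamiltonian.* Apply lemma 2.1, and put
$$\tilde K=K\circ\psi+\overline{K\circ\psi\circ\sigma}-K_2 .$$
This function is smooth. It equals $K\circ\psi$ on $M^-$, and the mirror image of $K\circ\psi$ on $M^+$. So it is $J$-holomorphic off $\{\operatorname{Im}I=0\}$, hence everywhere. On $\operatorname{Fix}\sigma$ it equals $K_2$.

Thus the restrictions of $\Omega_0$ and $K_2$ to $\operatorname{Fix}\sigma$ are analytic for the new analytic structure. Take an analytic Darboux chart for this structure, tangent at $0$ to the linear symplectic coordinates. In this chart $K_2$ becomes a real analytic hamiltonian $H=H_2+O(3)$.

The chart itself is a $C^\infty$ symplectic conjugacy between $H_2$ and $H$. Its Taylor series shows that the Birkhoff normal form of $H$ is $H_2$. The complexification of $H$ is $\tilde K$ on $(M,J,\Omega)$.

*Divergence.* Suppose that $H$ has a convergent normalization. Then the flow of $\tilde K$ is holomorphically conjugate to the complexified flow of $H_2$, so $0\in M$ is stable for it.

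On $\{\operatorname{Im}I=0\}$ the vector field of $\tilde K$ is that of $K_2$. This set is therefore invariant, and so is $M^-$. Near $\psi(0)$, the orbits of $K$ are the images under $\psi$ of the orbits of $\tilde K$ in $M^-$ and of the orbits of $K_2$ in $M^+$. Hence $\psi(0)$ is stable for $K$.

Let $y_*$ be the $y_1$ coordinate of $\psi(0)$, and fix a small $\tau_*\neq0$. Let $F$ be the period map of (6) on the slice $\tau=\tau_*$, regarded as a germ at $(x,I)=(0,0)$. Use the coordinates $x$ and
$$u=I-y_*x=xv,\qquad v=y_1-y_* .$$
The stability of $\psi(0)$ gives the hypothesis of lemma 2.2, so $(0,0)$ is stable for $F$. But following (6) along a path from $\tau=1$ to $\tau=\tau_*$ conjugates the germs $\hat F_0$ and $F$. This contradicts proposition 1.5.

So the complexified flow of $H$ is not stable at $0$, and no normalization converges. This instability persists when uncoupled oscillators are added, which proves the remark on $n\geq3$ in the introduction.

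Finally, H. Ito's theorem [It] states that at a non-resonant singular point, $n$ functionally independent analytic first integrals, one of them $H$, force the existence of a convergent normalization. So $H$ has no analytic first integral independent of $H$. $\diamondsuit$

### c) Proof of theorem 2.

The sufficiency of the Bruno condition is Rüssmann's theorem [Ru2]. Let $\alpha\in(0,1)$ be a non-Bruno number. For a small $r>0$ consider the smooth quadric
$$X=\{(x,y,I)\in\mathbf C^3:\ xy=I(r-I)\},$$
with
$$\Omega_0=i\,\frac{dx}x\wedge dI,\qquad \sigma(x,y,I)=(\bar y,\bar x,\bar I),\qquad \mathcal R(x,y,I)=(e(\alpha)x,e(-\alpha)y,I).$$
The form $\Omega_0$ extends to a holomorphic symplectic form on $X$. The set $S=\operatorname{Fix}\sigma$ is a round sphere, $\Omega_0$ restricts to a multiple of its area form, and $\mathcal R$ acts on it as the rotation of angle $2\pi\alpha$. The poles are at $I=0$ and $I=r$.

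Any map of the form $(x,I)\mapsto(xe^{xa},I+xb)$ lifts to $X$ by
$$y\mapsto e^{-xa}\big(y+b(r-2I-xb)\big).$$
Up to composition with the rotation, $\hat F_0$ has this form with holomorphic $a,b$. So it lifts to an injective holomorphic symplectic map $F'$, defined wherever $(x,I)$ is small.

In the same way $\mathcal W_1$, with $a,b$ smoothly extended across $\operatorname{Im}I=0$, lifts to a smooth map $\psi$. This map is holomorphic and symplectic on $\{\operatorname{Im}I>0\}$, and $F'\circ\psi=\psi\circ\mathcal R$ on $\{\operatorname{Im}I\geq0\}$. By continuity $\psi$ is symplectic at the points of $S$, so it is a local diffeomorphism there. It is injective on $S$ for $r$ small, because $\mathcal W_1$ is a local diffeomorphism at $(0,0)$ and the points of $S$ are determined by $(x,I)$. Hence $\psi$ is a diffeomorphism on a connected $\sigma$-invariant neighborhood $M$ of $S$.

Apply lemma 2.1. Near $S$ the diffeomorphism $F^-=\psi^{-1}F'\psi$ coincides with $\mathcal R$ on $M^+$, so it preserves $M^+$ and $M^-$. Define
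$$\tilde F=F^-\ \text{ on }M^-,\qquad \tilde F=\sigma F^-\sigma\ \text{ on }M^+ .$$
As a map into $\mathbf C^3$ it equals $F^-+\sigma F^-\sigma-\mathcal R$, so it is smooth. It is $J$-holomorphic off $\{\operatorname{Im}I=0\}$, hence everywhere near $S$. It commutes with $\sigma$ and equals $\mathcal R$ on $S$. So the rotation and the area form of $S$ are analytic for the new analytic structure.

Suppose that, for this structure, the rotation is analytically linearizable at a pole $o$, where $I=I_0\in\{0,r\}$. Then $o$ is stable for $\tilde F$. Considering the two halves $M^\pm$ as in the proof of theorem 1, we find that $\psi(o)=(0,y_*,I_0)$ is stable for $F'$.

Near this point, $x$ and $v=y-y_*$ are coordinates on $X$. The functions $x$ and
$$u=I(r-I)-y_*x=xv$$
are coordinates of the $(x,I)$ plane at $(0,I_0)$. Lemma 2.2 shows that $(0,I_0)$ is stable for $\hat F_0$, which contradicts proposition 1.5.

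It remains to return to the standard sphere. By Grauert's embedding theorem [Gr], compact real analytic manifolds which are diffeomorphic are analytically diffeomorphic. So $S$, with its new structure, is analytically diffeomorphic to $\mathbf S^2$. Moser's argument [Mo], with the analytic primitive given by Hodge theory for the round metric, then carries the area form analytically to a constant multiple of the standard one. The rotation of $S$ becomes the required diffeomorphism of $\mathbf S^2$. Its germ at a fixed point, read in an analytic Darboux chart, is formally but not analytically conjugate to the rotation. $\diamondsuit$
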